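# The Jensen–Varadhan large deviation principle for all weak solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the missing bound in the Jensen–Varadhan theory of one-dimensional scalar conservation laws. The viscous control cost of Bellettini, Bertini, Mariani and Novaga Γ-converges to the weighted positive entropy production on the whole path space, for convex and non-convex fluxes. Stochastic conservation laws with vanishing viscosity and noise satisfy a full large deviation principle with this rate function. So does the nearest-neighbour asymmetric exclusion process, for every asymmetry. For strictly convex or concave flux, the rate function is the positive production of a single entropy. The main tool is that a weak solution of finite cost is determined, up to a small uniform error in its primitive, by finitely many almost straight jumps.

## 1. Introduction

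### 1.1 Setting

Let $\mathbb X$ be $\mathbb R$ or $\mathbb T=\mathbb R/\mathbb Z$, and let $\Omega=(0,T)\times\mathbb X$. Throughout, $f\in C^1([0,1])$ is affine on no interval. The functions $D,\sigma$ are continuous on $[0,1]$, with $D>0$ on $[0,1]$ and $\sigma>0$ on $(0,1)$. Put $\omega=D/\sigma$.

Let $\mathcal X$ be the set of $[0,1]$-valued functions in $C([0,T];H^{-1}_{\rm loc}(\mathbb X))$, with convergence in that space and in $L^1_{\rm loc}$. We study weak solutions $u\in\mathcal X$ of
$$u_t+f(u)_x=0 .$$
For an entropy $\eta$ with flux $q$, where $q'=\eta'f'$, set
$$\mu_\eta(u)=\eta(u)_t+q(u)_x,\qquad 
\varrho_u(v,\cdot)=\partial_t(u-v)^++\partial_x\big[1_{u>v}(f(u)-f(v))\big].$$
For weak solutions and $\eta\in C^2$ we have $\mu_\eta=\int_0^1\eta''(v)\varrho_u(v,\cdot)\,dv$. For open $O\subset\Omega$ define
$$H(u;O)=\sup\{\langle\varrho_u,\phi\rangle:\ \phi\in C_c^\infty((0,1)\times O),\ 0\le\phi\le\omega(v)\}.$$
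When finite, this equals $\int\omega\,d\varrho_u^+$.

If $\int_0^1v(1-v)\omega\,dv<\infty$, an entropy with $\eta_*''=\omega$ and its flux $q_*$ are continuous on $[0,1]$. The Jensen–Varadhan functional is then
$$I_{JV}(u;O)=\sup\{\langle\mu_{\eta_*}(u),\varphi\rangle:\ \varphi\in C_c^\infty(O),\ 0\le\varphi\le1\}.$$
We omit $O$ when $O=\Omega$. Both functionals are $+\infty$ off the set of weak solutions.

The *skeleton equation* with control $g\in L^2(\Omega)$ and coefficient $b$ is
$$w_t+f(w)_x=\tfrac\varepsilon2(D(w)w_x)_x-(b(w)g)_x. \tag{1}$$
Its solutions are understood weakly, with $w\in\mathcal X$ and $w_x\in L^2_{\rm loc}([0,T]\times\mathbb X)$. Let $H_\varepsilon(w)$ be the infimum of $\frac1{2\varepsilon}\|g\|_2^2$ over the controls for which (1) holds with $b=\sqrt\sigma$.

### 1.2 Previous results

Jensen [Je] and Varadhan [Va] proved the large deviation upper bound with rate $I_{JV}$ for the totally asymmetric exclusion process (TASEP). They and Vilensky [Vi] proved the lower bound near special solutions. Varadhan described the obstacle: "one does not see at the moment how to produce a 'general' non-entropic solution".

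Bellettini, Bertini, Mariani and Novaga [BBMN] proved $\Gamma\text{-}\liminf H_\varepsilon\ge H$. They proved the converse for "entropy-splittable" solutions on which $\sigma$ is locally bounded below, assuming $f\in C^2$ and $D,\sigma\in C^\alpha$ with $\alpha>1/2$. They left the general case open. Mariani [M] obtained the corresponding partial result for a stochastic PDE. He also noted that $H=I_{JV}$ was not known in general.

Quastel and Tsai [QT] proved a full large deviation principle (LDP) for TASEP from determinantal formulas. Their rate function is the relaxation of $I_{JV}$ from a class of elementary solutions. For the partially asymmetric process, Das and Zhu [DZ] found the one-point upper-tail rate for step initial data. I know of no process-level LDP in that case.

The structure of solutions whose entropy productions are all measures was studied in [DOW1]. Concentration of the production on a rectifiable set was proved by Marconi [Ma] and by Ancona, Marconi and Talamini [AMT]. These works do not construct recovery sequences, and we do not use them.

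### 1.3 New results

**Theorem A.** *$H_\varepsilon$ Γ-converges to $H$ on $\mathcal X$.*

Next consider, on $\mathbb T$, Mariani's equation
$$du=\big[-f(u)_x+\tfrac\varepsilon2(D(u)u_x)_x\big]dt+\varepsilon^\gamma\big(a(u)\,j^\varepsilon*d\mathbf B\big)_x,\qquad u(0)=u_0^\varepsilon, \tag{2}$$
where $\mathbf B$ is a cylindrical Wiener process on $L^2(\mathbb T)$. Assume that $D$ is Lipschitz and that $a\in C^2([0,1])$ is positive on $(0,1)$, with $a(0)=a(1)=0$. Put $\sigma=a^2$. The $j^\varepsilon\in H^1(\mathbb T)$ are probability densities with
$$\lambda_\varepsilon:=\varepsilon^{2\gamma-2}\big(\|j^\varepsilon\|_2^2+\varepsilon\|\partial_xj^\varepsilon\|_2^2\big)\to0,\qquad \int_{|x|>\alpha\varepsilon}j^\varepsilon\to0\quad\text{for all }\alpha>0. \tag{3}$$
The data $u_0^\varepsilon$ are deterministic, take values in $[0,1]$, and converge weakly to $u_0$. For small $\varepsilon$, (2) has a unique strong solution, with values in $[0,1]$ and paths in $L^2(0,T;H^1)$ [M, Proposition 2.1].

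**Theorem B.** *The solutions of (2) satisfy an LDP on $\mathcal X$ with speed $\varepsilon^{1-2\gamma}$. The rate function is good. It equals $H(u)$ if $u(0)=u_0$, and $+\infty$ otherwise.*

**Theorem C.** *If $f'$ is strictly monotone and $\int v(1-v)\omega\,dv<\infty$, then $H=I_{JV}$ on $\mathcal X$. In particular, $I_{JV}(u)<\infty$ implies that $\mu_\eta(u)$ is a Radon measure for every $\eta\in C^2([0,1])$.*

Finally, consider the asymmetric simple exclusion process (ASEP) on $\mathbb Z$ or $\mathbb Z/N\mathbb Z$. Particles jump right at rate $p\in(\frac12,1]$ and left at rate $1-p$. Put
$$\nu=2p-1,\qquad f(v)=\nu v(1-v),\qquad D=1,\qquad\sigma(v)=v(1-v),$$
so that $\eta_*(v)=v\log v+(1-v)\log(1-v)$.

The integer height $\zeta_t$ has the occupation variables as its increments, $\zeta_t(x)-\zeta_t(x-1)=\xi_t(x)$. The value $\zeta(x)$ falls by one when a particle jumps from $x$ to $x+1$, and rises by one at the reverse jump. Set $h_N(t,x)=N^{-1}\zeta_{Nt}(Nx)$, linearly interpolated in $x$. Assume that $h_N(0)$ is deterministic and converges locally uniformly to $h_0$.

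**Theorem D.** *The processes $h_N$ satisfy an LDP in the Skorokhod space $D([0,T];C(\mathbb R))$ with speed $N$. The rate function is good. It equals $I_{JV}(h_x)$ if $h$ is a height function (§2) with $h(0)=h_0$ and $h_t+f(h_x)=0$ a.e., and $+\infty$ otherwise.*

For $p=1$, uniqueness of rate functions identifies the rate function of [QT] with $I_{JV}$ on all weak solutions.

### 1.4 Method

We follow the scheme of Dong, Zhang and Zhang [DZZ] for non-monotone quasilinear equations. They reduce the LDP to a controlled skeleton equation, obtain limits by compactness, and identify the limits by a uniqueness argument based on a smoothed $L^1$ norm, taken from [HZ].

In §6 we make that $L^1$ estimate quantitative in the viscosity, which removes the noise. What remains is to identify the limit of (1), and the limit equation has no uniqueness. Theorem 3.1 supplies a substitute. It lets us prescribe controls on finitely many segments only, so that their cost is known before the equation is solved.

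Several ingredients have precedents.

- Time-reversed shocks as optimal profiles go back to [Je, Va, BBMN].
- Paying only along finitely many paths resembles the planted networks of [DDV].
- The treatment of the unrectifiable part uses the notion of width from [ACP].
- The tilt in Lemma 7.3 is an ASEP form of the Rains–Emrah–Janjigian–Seppäläinen identity; compare [LS].

## 2. Preliminaries

Fix $L\ge1+\max|f'|$, and extend $f$ to a $C^1$ function on $\mathbb R$ with the same Lipschitz constant.

A *height function* is a Lipschitz $h:[0,T]\times\mathbb R\to\mathbb R$ with $0\le h_x\le1$. If $\mathbb X=\mathbb T$, we also require $h(t,x+1)-h(t,x)$ to be constant. Weak solutions in $\mathcal X$ are exactly the derivatives $h_x$ of height functions that satisfy
$$h_t+f(h_x)=0 \tag{4}$$
almost everywhere. We use three known facts.

**(F1)** The viscosity semigroup $S_r$ of (4) satisfies
$$|S_r\phi-S_r\psi|(x)\le\max_{|y-x|\le Lr}|\phi-\psi|(y). \tag{5}$$
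For a height function $k$ and an open set, the following are equivalent:

- $k$ is a viscosity solution in the set;
- $k(t,x)=S_rk(t-r,\cdot)(x)$ whenever the backward cone of slope $L$ and duration $r$ from $(t,x)$ lies in the set;
- (4) holds a.e. and $k_x$ is a Kruzhkov entropy solution in the set.

This is the equivalence of viscosity and entropy solutions [KR], localised by finite speed of propagation.

**(F2)** (Tartar and Murat [T].) Let $u_n$ take values in $[0,1]$. Suppose that for each $\eta\in C^2$, $\mu_\eta(u_n)$ is the sum of a sequence tending to $0$ in $H^{-1}_{\rm loc}$ and a locally bounded sequence of measures. Then $(u_n)$ is precompact in $L^1_{\rm loc}$.

**(F3)** (Panov [P, Theorem 1.4]; see also [AKR, §2].) An entropy solution in the complement of a line $x=st$ has strong traces $u^\pm(t)$. That is, for bounded intervals $I$,
$$\frac1r\int_I\int_0^r|u(t,st\pm y)-u^\pm(t)|\,dy\,dt\to0\qquad(r\to0).$$
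The required hypothesis is that $f(v)-sv$ is constant on no interval.

**Boxes.** The *box* of size $r$ based at $(t,x)$ and its *core* are
$$R=[t,t+r]\times[x-6Lr,x+6Lr],\qquad C=[t,t+r]\times[x-Lr,x+Lr].$$
Its bottom side is denoted $\partial_0R$. Boxes lie in $[0,T]\times\mathbb X$, and on $\mathbb T$ we require $12Lr<1$. Define
$$e_h(R)=r^{-1}\,|h(t+r,x)-S_rh(t,\cdot)(x)|.$$
This quantity depends only on $h|_R$, is continuous in $h$ and $R$, and is scale invariant. By (F1), $h$ is a viscosity solution in an open set if and only if $e_h$ vanishes on all boxes in that set.

**Wedges.** Given $u^\pm\in[0,1]$, let $v\mapsto sv+c_0$ be the chord of $f$ through $u^-$ and $u^+$, or the tangent if they coincide. A *wedge* is a translate, plus a constant, of
$$W(t,x)=u^\pm(x-st)-c_0t\qquad\text{for }\pm(x-st)\ge0.$$
It solves (4) a.e. Its *kink* is the line $x=st$, and $|s|\le L-1$.

Let $\rho_W(v)=\operatorname{sgn}(u^+-u^-)(sv+c_0-f(v))$ for $v$ between $u^-$ and $u^+$, and $\rho_W=0$ elsewhere. Then $\varrho_{W_x}=\rho_W(v)\,dv\,dt$ on the kink. Put
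$$c(W)=\int_0^1\omega\,\rho_W^+\,dv,\qquad c_\theta(W)=\int_0^1\omega\,(\rho_W-\theta)^+dv .$$
For $\theta>0$, the last integrand vanishes outside $[\frac\theta{2L},1-\frac\theta{2L}]$. Hence $c_\theta$ is finite and continuous in $(u^-,u^+)\in[0,1]^2$.

A box $R$ based at $z$ is *$\kappa$-flat with wedge $W$* if the kink passes through $z$, $W(z)=h(z)$, and $|h-W|\le\kappa r$ on $R$.

**Definition.** A height function $h$ is *tame* if, for each $\theta>0$, the sum $\sum r_i$ is bounded over finite disjoint families of boxes with $e_h(R_i)>\theta$.

It has *budget* $J<\infty$ if it is tame and, for all $\theta,\alpha>0$, there is $\kappa>0$ such that
$$\sum_i r_i\,(c_\theta(W_i)-\alpha)\le J \tag{6}$$
for every finite disjoint family of boxes $R_i$ that are $\kappa$-flat with wedges $W_i$.

We shall show that $h$ has budget $J$ exactly when (4) holds a.e. and $H(h_x)\le J$.

## 3. Finitely many flat boxes determine a tame function

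**Theorem 3.1.** *Let $h$ be tame and let $A,\delta>0$. There is $M<\infty$ such that, for every $\kappa>0$, there are finitely many disjoint $\kappa$-flat boxes $R_i$ with $\sum r_i\le M$ and the following property.*

*Let $\theta\ge0$, and let $k$ be a height function with $k(0)=h(0)$ and $|k_t-h_t|\le A$. Suppose that*

*(a) $k$ is a viscosity solution in $\Omega\setminus\bigcup C_i$;*

*(b) $\max_{C_i}|k-h|\le\max_{\partial_0R_i}|k-h|+\theta r_i$ for every $i$.*

*Then $|k-h|\le\delta+\theta T$ everywhere.*

A *graph* will mean the graph $\Gamma$ of an $L$-Lipschitz map $[0,T]\to\mathbb X$. We write $\Gamma(t)$ for its point at time $t$. If a box is based on $\Gamma$, then $\Gamma$ stays in its core throughout its time interval.

**Lemma 3.2.** *Let $h$ be tame, $\Gamma$ a graph and $\kappa>0$. Almost every $t$ lies in the time intervals of arbitrarily small $\kappa$-flat boxes based on $\Gamma$.*

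*Proof.* **Step 1.** For $m\in\mathbb N$, let $E_m$ be the set of times $t$ for which there are arbitrarily small boxes with
$$R\cap\Gamma=\emptyset,\qquad \operatorname{dist}(R,\Gamma(t))\le mr,\qquad e_h(R)>1/m.$$
We claim that $E_m$ is null. Suppose it has outer measure $\ell>0$.

Enlarge the time interval of each such box by $mr$ on both sides. The enlarged intervals form a Vitali cover of $E_m$. So every neighbourhood of $\Gamma$ contains finitely many disjoint such boxes with $\sum r\ge\ell/(4m+2)$. Their union is compact and misses $\Gamma$. We may therefore repeat the selection in a neighbourhood that misses this union, and continue indefinitely. This contradicts tameness.

**Step 2.** Take $t\in(0,T)\setminus\bigcup E_m$ at which $\Gamma$ is differentiable, with slope $s$. Along some sequence $r_n\to0$,
$$r_n^{-1}\big[h(\Gamma(t)+r_nz)-h(\Gamma(t))\big]\to h_\infty(z)$$
locally uniformly on $\mathbb R^2$. Since $t$ lies in no $E_m$, $e_{h_\infty}$ vanishes on all boxes that miss the line of slope $s$ through the origin. By (F1), off this line $\nabla h_\infty=(-f(u),u)$ for an entropy solution $u$.

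By (F3) and continuity of translations in $L^1$,
$$\int_0^1 r^{-2}\int_0^r\!\!\int_0^{7Lr}\big|u(\tau+\tau',s(\tau+\tau')\pm y)-u^\pm(\tau)\big|\,dy\,d\tau'\,d\tau\to0\qquad (r\to0).$$
Hence there are boxes based on the line in which $u$, rescaled to unit size, converges in $L^1$ to a function that is constant on each side of the line. The correspondingly rescaled $h_\infty$ converges uniformly to a continuous a.e. solution that is affine on each side. Such a function is a wedge. Thus $h_\infty$ has a $\kappa/2$-flat box, of some size $r_*$, based at some point $(\tau,s\tau)$.

For large $n$, the box of size $r_nr_*$ based at $\Gamma(t+r_n\tau)$ is then $\kappa$-flat for $h$.

**Step 3.** Let $G_l$ be the union of the open time intervals of all $\kappa$-flat boxes based on $\Gamma$ of size less than $1/l$. By Step 2, $G_l$ has positive upper density at almost every time. By the Lebesgue density theorem, its complement is null. Now intersect over $l$. ∎

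*Proof of Theorem 3.1.* Put $\beta=\delta/(2T)$ and $\alpha=\delta/(6A)$.

**Step 1: the bad set.** Let $B\subset\Omega$ be the set of points that are midpoints of the top sides of arbitrarily small boxes with $e_h>\beta$. This is a $G_\delta$ set. Boxes are balls for a norm, so tameness and the $5r$-covering lemma give $\mathcal H^1(B)<\infty$.

Choose graphs $\Gamma_1,\Gamma_2,\dots$ that maximise $\mathcal H^1(B\cap\bigcup\Gamma_j)$ among countable families. Then $B_0=B\setminus\bigcup\Gamma_j$ meets every graph in an $\mathcal H^1$-null set. By inner regularity, there are $m\ge1$ and pairwise disjoint compact sets $K_0\subset B_0$ and $K_j\subset B\cap\Gamma_j$, $1\le j\le m$, with
$$\mathcal H^1\Big(B\setminus\bigcup_{j=0}^mK_j\Big)<\alpha.$$
Set $M=mT$. This does not depend on $\kappa$.

**Step 2: the boxes.** For each $j\ge1$, Lemma 3.2 and Vitali's theorem give finitely many $\kappa$-flat boxes based on $\Gamma_j$. Their time intervals are disjoint and cover the time projection of $K_j$ up to measure $\alpha/m$. We take each box to meet $K_j$, and so small that boxes belonging to different $j$ are disjoint.

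Call these boxes $R_1,\dots,R_n$, with base times $t_i$. Then $\sum r_i\le M$. The time projection of $B\setminus(K_0\cup\bigcup C_i)$ has outer measure less than $2\alpha$. Choose an open $V\subset\mathbb R$ with $|V|<2\alpha$ that contains this projection, the time $T$, and all the $t_i$.

There is an open $U\supset K_0$ in which every graph spends time less than $\alpha/(n+1)$. Otherwise, for each $l$ some graph would spend at least that long within distance $1/l$ of $K_0$. By Arzelà–Ascoli and the reverse Fatou lemma, a limit graph would spend at least that long in $K_0\subset B_0$, which is impossible.

Put $O=U\cup(V\times\mathbb X)$. Then $B\subset O\cup\bigcup C_i$.

**Step 3: descents.** Let $d=|k-h|$. A *descent* from $z=(t,x)$ is an $L$-Lipschitz path over an interval $[\tau,t]$, ending at $z$, whose initial point $z'$ satisfies
$$d(z)\le d(z')+\beta(t-\tau)+A\cdot(\text{time spent by the path in }O). \tag{7}$$
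Order descents by extension backwards in time. Since $d$ is continuous, every chain has an upper bound. So there is a maximal descent. Suppose its initial time $\tau$ is positive.

If $z'\in O$, we could extend the path at constant $x$ inside $O$, because $|k_t-h_t|\le A$. So $z'\notin O$.

If $z'=(\tau,y)$ lies in no core, then $z'\notin B$. For small $r$, (a) and (5) give
$$d(z')\le\max_{|y'-y|\le Lr}d(\tau-r,y')+\beta r.$$
We could then extend the path by a straight segment.

Hence a maximal descent starts either at time $0$, or in a core $C_i$ at a time $\tau>t_i$.

**Step 4: conclusion.** Start from any point $z$ and follow a maximal descent. If it stops in $C_i$, use (b) to jump to a point of $\partial_0R_i$, losing at most $\theta r_i$. Then repeat. Each box is used at most once, so we reach time $0$ after at most $n+1$ descents.

The boxes used have disjoint time intervals. To see this, suppose that the descent from $z''\in\partial_0R_i$ stops in $C_j$. Then $t_j<t_i$. If also $t_i\le t_j+r_j$, then $z''$ is within horizontal distance $Lr_j$ of $C_j$. This puts $z''$ in $R_i\cap R_j$, which is empty.

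So the jumps lose at most $\theta T$ in total. The descents spend time at most $2\alpha$ in $V\times\mathbb X$ and at most $\alpha$ in $U$. Since $d=0$ at time $0$, summing (7) gives
$$d(z)\le\beta T+3A\alpha+\theta T=\delta+\theta T.\qquad∎$$

## 4. Finite entropy production gives a budget

Let $\mathcal E$ denote $H$, or $I_{JV}$ under the hypotheses of Theorem C.

**Lemma 4.1.** *On weak solutions $u=h_x$, where $h$ solves (4) a.e., the following hold.*

1. *$\mathcal E(u;\cdot)$ is monotone, is superadditive on disjoint open sets, and scales like length.*
2. *$\mathcal E(\cdot;O)$ is lower semicontinuous in $L^1_{\rm loc}(O)$.*
3. *$\mathcal E(W_x;R^\circ)=r\,c(W)$ if $R$ is based on the kink of $W$.*
4. *Sequences on which $\mathcal E(\cdot;O)$ is bounded are precompact in $L^1_{\rm loc}(O)$.*
5. *If $\mathcal E(u;O)=0$, then $h$ is a viscosity solution in $O$.*

*Proof.* Items 1–3 follow from the definitions. For $I_{JV}$, item 3 uses that $\rho_W$ has one sign.

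Suppose $\langle\mu_\eta,\varphi\rangle\le C\|\varphi\|_\infty$ for all $\varphi\ge0$. If $|\varphi|\le\chi\le1$ for a fixed cutoff $\chi$, then
$$\langle\mu_\eta,\varphi\rangle=\langle\mu_\eta,\varphi+\chi\rangle-\langle\mu_\eta,\chi\rangle\le2C+C_{\chi,\eta}.$$
So $\mu_\eta$ is locally bounded as a measure. Since $\inf\omega>0$, a bound on $H$ gives this for every convex $\eta\in C^2$, and hence for every $\eta\in C^2$. Items 4 and 5 for $H$ now follow from (F2) and (F1).

For $I_{JV}$, suppose $f$ is concave; the convex case is symmetric. For $v\ne v'$,
$$\begin{aligned}\Lambda(v,v')&:=(v-v')(q_*(v)-q_*(v'))-(f(v)-f(v'))(\eta_*(v)-\eta_*(v'))\\&=\tfrac12\int_{v'}^v\!\!\int_{v'}^v(f'(y)-f'(y'))(\eta_*'(y)-\eta_*'(y'))\,dy\,dy'<0.\end{aligned}$$
Along a sequence with bounded $I_{JV}$, Murat's lemma makes $\mu_{\eta_*}$ precompact in $H^{-1}_{\rm loc}$. Apply the div–curl lemma to $(u,f(u))$ and $(\eta_*(u),q_*(u))$. Almost every limiting Young measure $m$ then satisfies $\iint\Lambda\,dm\,dm=0$, so it is a Dirac mass. This proves item 4.

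For item 5 we use the argument of [DOW2]. Let $\phi$ be smooth, and let $h-\phi$ have a strict local extremum at $z$, with value $0$. Near $z$ put $\varphi_\tau=(\tau-|h-\phi|)^+$. For small $\tau$ this is a compactly supported Lipschitz function. Let $m$ be a limit, as $\tau\to0$, of the distribution of $u$ on $\{\varphi_\tau>0\}$ under normalised Lebesgue measure.

Since $\int\nabla\varphi_\tau=0$, we get $\nabla\phi(z)=(-\int f\,dm,\int v\,dm)$. Jensen's inequality gives $\phi_t+f(\phi_x)\ge0$ at $z$, as required at a minimum. At a maximum, $\langle\mu_{\eta_*},\varphi_\tau\rangle\le0$ gives
$$0\le\operatorname{Cov}_m(v,q_*)-\operatorname{Cov}_m(f,\eta_*)=\tfrac12\iint\Lambda\,dm\,dm.$$
So $m$ is a Dirac mass, and $\phi_t+f(\phi_x)=0$ at $z$. ∎

Items 2 and 4, with Arzelà–Ascoli for $h$, show that the rate functions in Theorems B and D are good.

**Proposition 4.2.** *If a height function $h$ solves (4) a.e. and $\mathcal E(h_x)\le J<\infty$, then $h$ has budget $J$.*

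*Proof.* By item 1, it suffices to prove two statements, uniformly over a.e. solutions on a box $R$ of size one.

First, $e_h(R)>\theta$ forces $\mathcal E(h_x;R^\circ)$ to exceed a positive constant depending on $\theta$. Otherwise, items 2 and 4 would give a limit with $\mathcal E=0$ and $e_h(R)\ge\theta$. This contradicts item 5.

Second, if $\kappa$ is small and $R$ is $\kappa$-flat with wedge $W$, then $\mathcal E(h_x;R^\circ)\ge c_\theta(W)-\alpha$. Otherwise there are $h_n$ and $W_n$, converging uniformly to the same wedge $W$, with $\mathcal E(\partial_xh_n;R^\circ)<c_\theta(W_n)-\alpha$. Items 2–4 and the continuity of $c_\theta$ then give $c(W)\le c_\theta(W)-\alpha$, which is false. ∎

## 5. Viscous controls: proofs of Theorems A and C

Call $b$ *admissible* if it is Lipschitz, $0\le b\le\sqrt\sigma$, and $b(0)=b(1)=0$. Extend $b$ and $D$ by constants outside $[0,1]$.

For a solution $w$ of (1), put $\Xi=b(w)g-\frac\varepsilon2D(w)w_x$. Its *potential* $k$ is defined up to a constant by $k_x=w$ and $k_t=-f(w)-\Xi$. The chain rule gives
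$$\mu_\eta(w)=-(\eta'(w)\Xi)_x+\eta''(w)w_x\Xi. \tag{8}$$
Take $\eta=v^2/2$ and test with $\chi(x)^2$ for a cutoff $\chi$. For $\varepsilon\le1$, Young's inequality gives
$$\varepsilon\iint\chi^2w_x^2\le C_\chi\big(1+\varepsilon^{-1}\|g\|_2^2\big). \tag{9}$$

For admissible $b$, equation (1) has a solution for every $g\in L^2$ and every $[0,1]$-valued initial datum. To see this, smooth the coefficients and data, keeping $b(0)=b(1)=0$. The constants $0$ and $1$ are solutions, so the classical solutions stay in $[0,1]$. Then pass to the limit using (9) and the Aubin–Lions lemma.

The next lemma is essentially in [BBMN].

**Lemma 5.1.** *Let $w^\varepsilon$ solve (1) with $b_\varepsilon^2\le\sigma$ and $\limsup\frac1{2\varepsilon}\|g^\varepsilon\|_2^2\le J<\infty$. Suppose the potentials $k^\varepsilon$ are bounded at the origin. Along a subsequence, $k^\varepsilon\to k$ locally uniformly and $w^\varepsilon\to k_x$ in $\mathcal X$. The limit solves (4) a.e., and $H(k_x)\le J$.*

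*Proof.* By (9), $\Xi=O(\sqrt\varepsilon)$ in $L^2_{\rm loc}$ and $w_x\Xi$ is bounded in $L^1_{\rm loc}$. So (8) and (F2) give compactness in $L^1_{\rm loc}$.

The potentials are $1$-Lipschitz in $x$, and their time derivatives are bounded in $L^2_{\rm loc}$. They are therefore locally equicontinuous. This gives the stated convergence and (4).

For $0\le\phi\le\omega$ as in the definition of $H$, (8) yields
$$\langle\varrho_{w^\varepsilon},\phi\rangle=\iint\phi(w^\varepsilon,t,x)\,w^\varepsilon_x\Xi+\iint\Xi\int_0^{w^\varepsilon}\phi_x\,dv.$$
The last term tends to $0$. Also $w_x\Xi\le b^2g^2/(2\varepsilon D)$, so the first term is at most $\frac1{2\varepsilon}\|g^\varepsilon\|_2^2$. Let $\varepsilon\to0$ and take the supremum over $\phi$. ∎

We need a comparison principle. Write
$$\mathcal L\phi=\phi_t+f(\phi_x)-\tfrac\varepsilon2D(\phi_x)\phi_{xx}+b(\phi_x)g,$$
with $b$ admissible and $g$ bounded. Let $k,\phi$ be continuous on a rectangle, with $k_t,\phi_t,k_{xx},\phi_{xx}\in L^2$. *If $\mathcal Lk\le\mathcal L\phi$ a.e., and $k\le\phi$ on the bottom and lateral sides, then $k\le\phi$.*

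Indeed, multiply the difference of the two sides by $y=(k-\phi)^+$. The term $D(k_x)k_{xx}$ is the $x$-derivative of a primitive of $D$ evaluated at $k_x$. Integration by parts gives
$$\tfrac12\tfrac d{dt}\|y\|_2^2+\tfrac\varepsilon2(\min D)\|y_x\|_2^2\le C\|y\|_2\|y_x\|_2 ,$$
and Gronwall's inequality gives $y=0$.

**Proposition 5.2.** *Let $h$ have budget $J$, and let $[0,1]$-valued data $u_0^\varepsilon$ converge weakly to $h_x(0)$. Let $j^\varepsilon$ be the Dirac mass, or probability densities satisfying the second condition in (3).*

*There are admissible $b_\varepsilon$ and controls $g^\varepsilon$ with $\limsup\frac1{2\varepsilon}\|g^\varepsilon\|_2^2\le J$ such that solutions of (1), with control $j^\varepsilon*g^\varepsilon$ and datum $u_0^\varepsilon$, converge to $h_x$ in $\mathcal X$. Their potentials converge to $h$. If $\sqrt\sigma$ is admissible, one can take $b_\varepsilon=\sqrt\sigma$.*

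*Proof.* Fix $\delta\in(0,1)$. Take $M$ from Theorem 3.1 with $A=\|h_t\|_\infty+\max_{[0,1]}|f|$. Choose $\kappa\le\delta$ so that (6) holds with $\theta=\delta$ and $\alpha=\delta/M$. The boxes of Theorem 3.1 then satisfy
$$\sum r_ic_\delta(W_i)\le J+\delta.$$
Choose an admissible $b$ with $b^2\ge\sigma/(1+\delta)$ on $[\frac\delta{2L},1-\frac\delta{2L}]$.

**Step 1: the control.** For a wedge $W$, write $\rho=\rho_W$ and $\varsigma=\operatorname{sgn}(u^+-u^-)$. Let $U$ go from $u^-$ to $u^+$ according to
$$\tfrac12D(U)U'=\varsigma\Big(|\rho(U)|+\delta\sqrt{|U-u^-||U-u^+|}\Big).$$
The reciprocal of the square root is integrable. So $U\in C^1(\mathbb R)$ can be taken equal to $u^-$ to the left of a bounded interval and to $u^+$ to its right. If $u^-=u^+$, take $U$ constant.

Set $G=2\varsigma(\rho(U)-\delta)^+/b(U)$, with $G=0$ where the numerator vanishes. Then $G$ is continuous and has compact support. Changing variables to $v=U$ gives
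$$\tfrac12\int_{\mathbb R}G^2\le\int\frac D{b^2}(\rho-\delta)^+dv\le(1+\delta)c_\delta(W).$$
Since $f(U)-sU-c_0=-\varsigma\rho(U)$ and $\rho+|\rho|=2\rho^+$, we also have
$$\big|f(U)-sU-c_0-\tfrac12D(U)U'+b(U)G\big|\le3\delta. \tag{10}$$
With $(t_i,x_i)$ the base point of $R_i$, define
$$g^\varepsilon(t,x)=\sum_i1_{[t_i,t_i+r_i]}(t)\,G_i\Big(\frac{x-x_i-s_i(t-t_i)}\varepsilon\Big).$$
For small $\varepsilon$, the $i$th term is supported in $C_i$. Hence
$$\tfrac1{2\varepsilon}\|g^\varepsilon\|_2^2\le(1+\delta)(J+\delta).$$
Moreover $\|j^\varepsilon*g^\varepsilon\|_2\le\|g^\varepsilon\|_2$. Uniform continuity of the $G_i$ gives $\|j^\varepsilon*g^\varepsilon-g^\varepsilon\|_\infty\to0$.

Let $k^\varepsilon$ be the potential of a solution with control $j^\varepsilon*g^\varepsilon$, normalised by $k^\varepsilon(0,0)=h(0,0)$. Let $k$ be any limit given by Lemma 5.1. Then $k(0)=h(0)$ and $|k_t-h_t|\le A$. We check (a) and (b) of Theorem 3.1.

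**Step 2: condition (a).** Let $\phi$ be smooth. Suppose $k-\phi$ has a strict local maximum at a point outside the cores where $\phi_t+f(\phi_x)>0$. On a small rectangle around this point, the control tends to zero uniformly. So $\mathcal L\phi\ge0=\mathcal Lk^\varepsilon$ there for small $\varepsilon$.

By comparison, $k^\varepsilon-\phi$ attains its maximum on the boundary of the rectangle. In the limit, this contradicts strictness. Minima are treated in the same way.

**Step 3: condition (b).** Fix one box, translate its base point to the origin, and drop the index. Put
$$\phi^\varepsilon=W(0,0)+\varepsilon\int_0^{(x-st)/\varepsilon}U-c_0t .$$
Then $\phi^\varepsilon=W+O(\varepsilon)$. By (10), $|\mathcal L\phi^\varepsilon|\le3\delta+o(1)$ on $R$.

Take a smooth nondecreasing $\chi$ that vanishes on $(-\infty,0]$ and satisfies $\chi(3Lr)\ge\max_R|k^\varepsilon-\phi^\varepsilon|$ for all small $\varepsilon$. Define
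$$\phi^\pm=\phi^\varepsilon\pm\Big(\max_{\partial_0R}|k^\varepsilon-\phi^\varepsilon|+4\delta t+\chi(|x|+Lt-3Lr)\Big).$$
Where $|x|\le2Lr$, the $\chi$ term vanishes, so $\pm\mathcal L\phi^\pm\ge\delta-o(1)$. Where $|x|\ge2Lr$, the function $\phi^\varepsilon$ is an affine solution of (4) and the control is $o(1)$. There
$$\pm\mathcal L\phi^\pm\ge4\delta+(L-\max|f'|)\chi'-o(1).$$
On the bottom and lateral sides, $\phi^-\le k^\varepsilon\le\phi^+$. By comparison, this holds on all of $R$. Letting $\varepsilon\to0$ gives
$$\max_C|k-W|\le\max_{\partial_0R}|k-W|+4\delta r .$$
By flatness, (b) holds with $\theta=6\delta$.

**Step 4.** Theorem 3.1 gives $|k-h|\le(1+6T)\delta$ for every limit $k$. Now let $\delta\to0$ sufficiently slowly with $\varepsilon$. The potentials converge locally uniformly to $h$, and Lemma 5.1 upgrades this to convergence in $\mathcal X$. ∎

Combining Proposition 5.2 with Lemma 5.1 gives the converse of Proposition 4.2.

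**Corollary 5.3.** *If $h$ has budget $J$, then $h$ solves (4) a.e. and $H(h_x)\le J$.*

**Proof of Theorem A.** Lemma 5.1 is the liminf inequality. If $H(u)<\infty$, apply Propositions 4.2 and 5.2 with $J=H(u)$ and the Dirac mass. Since $b_\varepsilon\le\sqrt\sigma$, the resulting solutions satisfy $H_\varepsilon(w^\varepsilon)\le\frac1{2\varepsilon}\|g^\varepsilon\|_2^2$. They form a recovery sequence. ∎

**Proof of Theorem C.** Proposition 4.2 for $I_{JV}$ and Corollary 5.3 give $H\le I_{JV}$.

Conversely, take $\omega_n\in C_c^\infty(0,1)$ with $0\le\omega_n\le\omega$ and $\omega_n\to\omega$ pointwise. Let $\eta_n''=\omega_n$, with $\eta_n,\eta_n',q_n$ equal to $\eta_*,\eta_*',q_*$ at $v=1/2$. By dominated convergence, $(\eta_n,q_n)\to(\eta_*,q_*)$ uniformly. For $0\le\varphi\le1$,
$$\langle\mu_{\eta_n},\varphi\rangle=\langle\varrho_u,\omega_n\varphi\rangle\le H(u).$$
Letting $n\to\infty$ gives $I_{JV}\le H$. ∎

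## 6. Removing the noise: proof of Theorem B

Let $g$ be a predictable control with $\|g\|_{L^2(\Omega)}$ almost surely bounded, and put $\tilde g=j^\varepsilon*g$. Let $u^{\varepsilon,g}$ solve (2) with $\mathbf B$ replaced by $\mathbf B-\varepsilon^{-\gamma}\int_0^\cdot g$. It exists by Girsanov's theorem. Let $w^{\varepsilon,g}$ solve (1) with $b=a$, control $\tilde g$ and datum $u_0^\varepsilon$.

**Lemma 6.1.** *For each $M$, uniformly over controls with $\mathbb E\|g\|_2^2\le M\varepsilon$,*
$$\sup_{t\le T}\|u^{\varepsilon,g}(t)-w^{\varepsilon,g}(t)\|_{L^1}\to0\quad\text{in probability.}$$

*Proof.* Write $y=u-w$ and $\psi(y)=\sqrt{y^2+\kappa^2}$. Then $0\le\psi''\le1/\kappa$ and $y^2\psi''\le\kappa$. The deterministic terms in the evolution of $\int\psi(y)\,dx$ contribute
$$\int\psi''(y)\,y_x\Big[f(u)-f(w)+(a(u)-a(w))\tilde g-\tfrac\varepsilon2D(u)y_x-\tfrac\varepsilon2(D(u)-D(w))w_x\Big]dx.$$
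The coefficients are Lipschitz, so by Young's inequality this is at most
$$C\kappa\int\big(\varepsilon^{-1}(1+\tilde g^2)+\varepsilon w_x^2\big)dx. \tag{11}$$

Applied to two solutions of (1), with $\kappa\to0$, this estimate proves uniqueness, as in [DZZ]. Uniqueness and the compactness given by (9) show that $w$ depends continuously and non-anticipatively on $g$. So $w$ is adapted, and the Itô formula of [DHV, Appendix A] applies.

For an orthonormal basis $(e_l)$ of $L^2(\mathbb T)$,
$$\varepsilon^{2\gamma}\sum_l\big|(a(u)\,j^\varepsilon*e_l)_x\big|^2\le C\varepsilon\lambda_\varepsilon(1+\varepsilon u_x^2). \tag{12}$$
In Itô's formula for $\|u\|_2^2$, the diffusion absorbs the gradient term in (12). Together with (9), this gives $\varepsilon\,\mathbb E\iint(u_x^2+w_x^2)\le C_M$.

Itô's formula for $\int\psi(y)$, with (11) and (12), now gives
$$0\le\|y(t)\|_{L^1}\le Y_t+\mathcal M_t,\qquad \mathbb EY_T\le C_M\Big(\frac\kappa\varepsilon+\frac{\varepsilon\lambda_\varepsilon}\kappa\Big).$$
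Here $Y$ is nonnegative and increasing, and $\mathcal M$ is a continuous local martingale starting at $0$. Choose $\kappa=\varepsilon\sqrt{\lambda_\varepsilon}$. Optional stopping gives
$$\mathbb P\big(\sup_t\|y(t)\|_{L^1}>\alpha\big)\le C_M\sqrt{\lambda_\varepsilon}/\alpha.\qquad∎$$

**Proof of Theorem B.** Let $F$ be bounded and Lipschitz on $\mathcal X$. The variational representation of [BD] gives
$$-\varepsilon^{2\gamma-1}\log\mathbb E\,e^{-\varepsilon^{1-2\gamma}F(u^\varepsilon)}=\inf_g\mathbb E\Big[\tfrac1{2\varepsilon}\|g\|_2^2+F(u^{\varepsilon,g})\Big].$$
Since $F$ is bounded, only controls with $\mathbb E\|g\|_2^2\le M\varepsilon$ matter, where $M$ depends on $F$. By Lemma 6.1, the right side equals
$$\inf_{g\in L^2(\Omega)}\Big[\tfrac1{2\varepsilon}\|g\|_2^2+F(w^{\varepsilon,g})\Big]+o(1).$$
This converges to $\inf\{H(u)+F(u):u(0)=u_0\}$. The lower bound on the limit follows from Lemma 5.1 and $\|\tilde g\|_2\le\|g\|_2$. The upper bound follows from Propositions 4.2 and 5.2.

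For a good rate function, this Laplace principle for bounded Lipschitz functions implies the LDP [DE, §1.2]. ∎

## 7. The exclusion process: proof of Theorem D

Take $L=2$. For this flux, $0\le\omega\rho_W^+\le1$. Hence $c(W)\le1$, and $c$ is continuous in $(u^-,u^+)\in[0,1]^2$. By Dini's theorem, $c_\theta\to c$ uniformly as $\theta\to0$.

Truncating the slopes of a wedge to $[\kappa,1-\kappa]$ changes it by at most $C\kappa r$ on a box based on its kink.

### 7.1 Locality

Attach to each site $x$ independent Poisson clocks of rates $p$ and $1-p$. When they ring, replace $\zeta(x)$ by, respectively,
$$\max\{\zeta(x-1),\zeta(x+1)-1\},\qquad\min\{\zeta(x-1)+1,\zeta(x+1)\}.$$
This constructs ASEP. Both updates are contractions in the supremum norm.

An *$R$-trajectory* is a rescaled height process on the time interval of $R$ that uses the given clocks inside $R$. Its initial heights and its clocks outside $R$ are arbitrary.

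Let $\mathsf{Fast}(R)$ be the event that a time-ordered chain of rings at consecutive sites in $R$ leads from within two sites of a lateral side to within two sites of the core. For large $N$,
$$\mathbb P(\mathsf{Fast}(R))\le2\,\mathbb P\big(\mathrm{Poisson}(rN)\ge5rN\big)\le e^{-2rN}.$$
Off this event, the values on the core depend only on the bottom data and the clocks in $R$. Any two $R$-trajectories then satisfy
$$\sup_C|k^1-k^2|\le\sup_{\partial_0R}|k^1-k^2|. \tag{13}$$
Events determined by the clocks in non-overlapping boxes are independent. Their probabilities can be computed on $\mathbb Z$, even when the process lives on a ring.

Let $\mathcal K$ be the compact set of height functions with $h(0)=h_0$ and $|h_t|\le2$.

**Lemma 7.1.** *For every neighbourhood $\mathcal O$ of $\mathcal K$, there is $c>0$ such that $\mathbb P(h_N\notin\mathcal O)\le e^{-cN^2}$ for large $N$.*

*Proof.* In a fixed macroscopic rectangle, the number of rings is at most $2N^2$ times the area, except with probability $e^{-cN^2}$. Each ring changes a spatial integral of $h_N$ by at most $N^{-2}$, and $h_N$ is $1$-Lipschitz in $x$.

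Consider realisations that obey this bound on all cells of finer and finer finite grids, covering larger and larger sets, with $N\to\infty$ sufficiently fast. Any such sequence has a subsequence converging locally uniformly to an element of $\mathcal K$. Hence, for a given $\mathcal O$, a single finite grid suffices. ∎

We use the hydrodynamic limit in the following form. If the rescaled initial heights are independent of the clocks and converge in probability to $\phi$, then $h_N\to S_t\phi$ locally uniformly in probability.

For product initial laws with compactly supported density profile, heights are particle counts, and this is Rezakhanlou's theorem [R]. Estimate (13) extends it to all initial data. The proof of Lemma 7.1 gives uniformity in time.

### 7.2 Two local estimates

**Lemma 7.2.** *For every $\theta>0$ there is $\iota_\theta>0$ with the following property. For each box $R$ there is an event $\mathsf{Bad}_\theta(R)$, determined by the clocks in $R$, outside which every $R$-trajectory has $e(R)\le\theta$. For large $N$,*
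$$\mathbb P(\mathsf{Bad}_\theta(R))\le e^{-\iota_\theta rN}.$$

*Proof.* Work in unscaled variables on $\mathbb Z$, and let $\Phi_{t,t'}$ be the random flow of heights. For an integer $K$, put
$$X_{i,j}=\sup_\zeta\ \sup_{jLK\le x\le(j+1)LK}\big|\Phi_{iK,(i+1)K}\zeta-S_K\zeta\big|(x).$$
These variables are identically distributed, and different rows $i$ are independent.

Up to constants, the rescaled initial data on a bounded interval form a totally bounded set. So the hydrodynamic limit and (13) give $X_{0,0}/K\to0$ in probability. Also, $X_{0,0}$ is at most $CK$ plus the number of rings at one site. Thus $\mathbb Ee^{\lambda X_{0,0}/K}\to1$ as $K\to\infty$, for each $\lambda$.

Choose $\lambda$ with $6e^{-\lambda\theta/2}\le e^{-1}$. Then choose $K$ with $\mathbb Ee^{\lambda X_{0,0}/K}\le2$.

Iterate (5). For all $\zeta$ at once, $|\Phi_{0,mK}\zeta-S_{mK}\zeta|(x)$ is bounded by the maximum of $\sum_{i<m}X_{i,j_i}$ over at most $3^m$ paths with $|j_i-j_{i+1}|\le1$. This maximum exceeds $\theta mK/2$ with probability at most
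$$3^m2^me^{-\lambda\theta m/2}\le e^{-m}.$$
Take $m=\lfloor rN/K\rfloor$. The remaining time adds at most $CK$ plus a Poisson variable of mean at most $K$. That contribution exceeds $\theta rN/2$ with superexponentially small probability.

Define $\mathsf{Bad}_\theta(R)$ as the union of $\mathsf{Fast}(R)$ and the event that some initial datum, evolved with the clocks in $R$ alone, has $e(R)>\theta$. The estimate follows from (13). ∎

Let $R$ be based on the kink of a wedge $W$ with $u^\pm\in(0,1)$. Let $W_N$ be the trajectory that starts from $\lfloor NW\rfloor/N$ and uses only the clocks in $R$. Define
$$\mathsf F_\kappa(R,W)=\mathsf{Fast}(R)\cup\big\{\sup_C|W_N-W|\le3\kappa r\big\},\qquad \mathsf E_\kappa(R,W)=\mathsf F_\kappa(R,W)\setminus\mathsf{Fast}(R).$$
Both events are determined by the clocks in $R$. By (13), for large $N$,
$$\text{if some $R$-trajectory is within $\kappa r$ of $W$ on $R$, then $\mathsf F_\kappa(R,W)$ occurs.} \tag{14}$$

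**Lemma 7.3.** *Let $\lambda=\big(\log\frac{u^-(1-u^+)}{u^+(1-u^-)}\big)^+$. For every $\kappa>0$,*
$$e^{-Nr\,c(W)-o(N)}\le\mathbb P(\mathsf E_\kappa)\le\mathbb P(\mathsf F_\kappa)\le e^{-Nr(c(W)-3\lambda\kappa)+o(N)}.$$

*Proof.* If $u^-\le u^+$, then $W$ is a viscosity solution and $c(W)=0$. The claim follows from the hydrodynamic limit.

Suppose $u^->u^+$. Put the base point at the origin, with $W(0,0)=0$. Let $\pi_y$ be the product measure with density $u^-$ at sites $x\le y$ and $u^+$ at sites $x>y$. Start the process from $\pi_0$, with $\zeta_0(0)=0$.

**Time reversal.** For $z\in\mathbb C$, let $\mathcal A_z$ generate the semigroup $F\mapsto\mathbb E_\xi[e^{z(\zeta_t(0)-\zeta_0(0))}F(\xi_t)]$. Let $\mathcal A_z^*$ be the same operator with the two jump rates exchanged. For local functions $F,G$,
$$\int G\,\mathcal A_{\lambda+z}F\,d\pi_0=\int F\,\big(\mathcal A^*_{-z}-\nu(u^--u^+)\big)G\,d\pi_0. \tag{15}$$
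To check this, sum over the bonds in $[-l,l]$ for large $l$.

- The jump terms agree after exchanging the two occupation variables on each bond. This exchange preserves $\pi_0$ except on the bond $(0,1)$. There the ratio $\pi_0(10)/\pi_0(01)=e^\lambda$ cancels the weight $e^{\mp\lambda}$.
- The diagonal terms differ by $-\nu\sum(\xi(x)-\xi(x+1))=-\nu(\xi(-l)-\xi(l))$. This is independent of $FG$ and has mean $-\nu(u^--u^+)$.

Both operators are bounded perturbations of exclusion generators, so local functions form a core for each. Hence (15) extends to the semigroups.

Put $n=rN$, and apply this duality on successive time intervals with imaginary values of $z$. It shows that $e^{\lambda\zeta_n(0)+\nu(u^--u^+)n}$ is a probability density. Under this density, the time-reversed height process is, up to an additive constant, ASEP with exchanged rates started from $\pi_0$.

Let $y=\lfloor sn\rfloor$. Multiplying by $(d\pi_y/d\pi_0)(\xi_n)$ gives the density
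$$Z=\exp\Big(\lambda\zeta_n(y)+\nu(u^--u^+)n-y\log\frac{1-u^+}{1-u^-}\Big),$$
under which the reversed process starts from $\pi_y$.

The jump from $u^-$ to $u^+$ is entropic for the flux $-f$. So the hydrodynamic limit for the reversed process, together with $\zeta_0(0)=0$, shows that under $Z\,d\mathbb P$ the rescaled height converges to $W$ in probability, uniformly on $R$.

**The exponent.** Direct integration gives
$$c(W)=\int_{u^+}^{u^-}\frac{f(v)-sv-c_0}{v(1-v)}\,dv=\nu(u^--u^+)-s\log\frac{1-u^+}{1-u^-}-c_0\lambda.$$
Since $W(n,sn)=-c_0n$, it follows that
$$Z=\exp\big(n\,c(W)+\lambda(\zeta_n(y)-W(n,y))+O(1)\big). \tag{16}$$

**Lower bound.** Let $\kappa'\le\kappa$. The event that the height is within $\kappa'r$ of $W$ on $R$ has $Z\,d\mathbb P$-probability tending to one. By (16), its $\mathbb P$-probability is at least $e^{-n(c(W)+\lambda\kappa')-O(1)}$. Use (14), subtract $\mathbb P(\mathsf{Fast})\le e^{-2n}$, and let $\kappa'\to0$.

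**Upper bound.** The initial heights are independent of the clocks. With probability tending to one, they are within $o(n)$ of $W$ on the bottom side. When this holds and $\mathsf E_\kappa$ occurs, (13) and (16) give $Z\ge e^{n(c(W)-3\lambda\kappa)-o(n)}$. Since $\mathbb EZ=1$, this bounds $\mathbb P(\mathsf E_\kappa)$. Adding $\mathbb P(\mathsf{Fast})$ does not affect the bound, because $c(W)\le1$. ∎

### 7.3 The upper bound

For $h\in\mathcal K$, define
$$J(h)=-\inf_{\mathcal O\ni h}\limsup_N N^{-1}\log\mathbb P(h_N\in\mathcal O),$$
with $\mathcal O$ open. By Lemma 7.1 and compactness of $\mathcal K$, it suffices to show that $J(h)$ is at least the claimed rate. Suppose $J=J(h)<\infty$. We show that $h$ has budget $J$.

Take finitely many disjoint boxes with $e_h(R_i)>\theta$. If $h_N$ is close enough to $h$, all the events $\mathsf{Bad}_\theta(R_i)$ occur. Independence and Lemma 7.2 give $\iota_\theta\sum r_i\le J$. So $h$ is tame.

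Now take finitely many disjoint $\kappa$-flat boxes with wedges $W_i$. Truncate the slopes to $[\kappa,1-\kappa]$, obtaining wedges $W_i'$ with $\lambda\le2\log(1/\kappa)$. If $h_N$ is close enough to $h$, (14) shows that all the events $\mathsf F_{C\kappa}(R_i,W_i')$ occur. Independence and Lemma 7.3 give
$$\sum r_i\big(c(W_i')-6C\kappa\log(1/\kappa)\big)\le J.$$
Since $c$ is uniformly continuous, this implies (6) for small $\kappa$.

By Corollary 5.3 and Theorem C, $h$ solves (4) a.e. and $I_{JV}(h_x)\le J$.

### 7.4 The lower bound

Let $h$ have finite rate $J$, and fix $\delta>0$. By Proposition 4.2, $h$ has budget $J$. Take $M$ from Theorem 3.1 with $A=4$. Choose $\theta$ so that $c-c_\theta\le\delta/M$. Then choose $\kappa\le\delta$ so that (6) holds with $\alpha=\delta/M$.

Apply Theorem 3.1 with a sufficiently small flatness parameter, and truncate the slopes. We obtain boxes $R_i$ that are $\kappa$-flat with wedges $W_i$ whose slopes lie in $(0,1)$, and
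$$\Sigma:=\sum r_ic(W_i)\le J+2\delta.$$
By Lemma 7.3 and independence, there is a sequence $\kappa_N\to0$ such that
$$\mathsf E=\bigcap_i\mathsf E_{\kappa_N}(R_i,W_i)\qquad\text{satisfies}\qquad\mathbb P(\mathsf E)\ge e^{-N\Sigma-o(N)}. \tag{17}$$

By Lemma 7.1, the laws of $h_N$ conditioned on $\mathsf E$ are tight, and their limits are supported on $\mathcal K$. Let $k$ have one of these limit laws. By (13),
$$\max_{C_i}|k-W_i|\le\max_{\partial_0R_i}|k-W_i|\qquad\text{almost surely.}$$
So condition (b) of Theorem 3.1 holds with error $2\kappa r_i$.

For condition (a), fix a box $R'$ that misses the cores, and let $\theta'>0$. Cut the kink in $R_i$ into $m$ pieces of equal duration. Let $R_{ij}$ be the box of size $r_i/m$ based at the start of the $j$th piece. These boxes do not overlap. Since $|s_i|<L$, they lie in $C_i$ when $m$ is large, and so they miss $R'$.

On $\mathsf E$, the reference trajectory of $R_i$ is within $o(1)$ of $W_i$ on $C_i$. By (14), for each fixed $\kappa'>0$ and large $N$,
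$$\mathsf E\subset\bigcap_{i,j}\mathsf F_{\kappa'}(R_{ij},W_i).$$
Independence and Lemmas 7.2 and 7.3 give
$$\mathbb P\big(\mathsf E\cap\mathsf{Bad}_{\theta'}(R')\big)\le\exp\Big(-N\Big[\Sigma-3\kappa'\sum_i r_i\lambda_i+\iota_{\theta'}r'\Big]+o(N)\Big).$$
Take $\kappa'$ small and compare with (17). This shows that $\mathbb P(\mathsf{Bad}_{\theta'}(R')\mid\mathsf E)\to0$.

Hence $e_k(R')=0$ almost surely, simultaneously for all rational boxes that miss the cores. By continuity, this holds for all boxes that miss the cores. This is condition (a).

Theorem 3.1 now gives $|k-h|\le(1+2T)\delta$ almost surely. For any neighbourhood $\mathcal O$ of $h$ and all small $\delta$, we therefore have $\mathbb P(h_N\in\mathcal O\mid\mathsf E)\to1$. By (17),
$$\liminf_N N^{-1}\log\mathbb P(h_N\in\mathcal O)\ge-J-2\delta.$$
Letting $\delta\to0$ completes the proof of Theorem D. ∎
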